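\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\PP{\mathbb P}
\newcommand\OO{\mathcal O}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\bt{\mathbf t}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}

\title[Irrational nef thresholds on symmetric products]{Irrational nef thresholds on\\ symmetric products of explicit curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Let $\tau(C)$ be the nef threshold of the second symmetric product of
  a smooth curve $C$.  We show that $\tau$ takes infinitely many values
  in genus $6$, which answers a question of Ross.  We also give
  explicit curves of genus $6$ over $\QQ$ for which $\tau$ has the
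  irrational value $\sqrt 6$.  Their symmetric products contain
  infinitely many negative curves, and their thresholds increase on
  reduction modulo all but finitely many primes.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective curve of genus $g\ge 2$.  On the surface
$C^{(2)}$ we write $x$ for the class of the curves $p+C$ and $\delta$
for the class of the diagonal $\Delta$.  In the plane spanned by $x$ and
$\delta$ one edge of the nef cone is orthogonal to $\delta$, and the
other is determined by the threshold
$$\tau(C)=\min\,\{s\ge 0 : (s+1)x-(\delta/2)\text{ is nef}\,\}.$$
The class in this formula has square $s^2-g$, so $\tau(C)\ge\sqrt g$.

\begin{conj}[Kouvidakis]\label{conj:K}
  The equality $\tau(C)=\sqrt g$ holds for very general curves of genus
  $g\ge 4$.
\end{conj}

Kouvidakis \cite{K} proved this for square $g$.  For $g\ge 10$ it
follows, by \cite{CK} or \cite{Ross}, from the Nagata conjecture, which
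has recently been proved by OpenAI \cite{OAI} (see also \cite{LU2}).
For $5\le g\le 8$ upper bounds are given in \cite{Ross,Bas}.

The equality for non-square $g\ge10$ is obtained by degeneration, and so
it holds outside countably many unidentified subvarieties of $M_g$.
This leaves two questions.  The first is whether finitely many
subvarieties would do.  Ross showed that in each genus the values of
$\tau$ can accumulate only at $\sqrt g$, and asked whether they are in
fact finite in number \cite[2.3, 2.4]{Ross}.  The second is whether an
irrational threshold is attained by any curve that can be written down,
or by any curve over a number field.

We answer both questions using the pencil of plane sextics
\begin{equation}\label{eq:pencil}
  \prod_{j=0}^2\,(3v_j^2-v_0^2-v_1^2-v_2^2)
  =a\,(v_0^6+v_1^6+v_2^6-3v_0^2v_1^2v_2^2).
\end{equation}
For $a\notin\{-1,0,2,3\}$ the normalisation $C_a$ is a smooth curve of
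genus $6$ with an action of the symmetric group $S_4$.  For instance
$C_8$ is Wiman's sextic.

\begin{thm}\label{thm:infinite}
  The function $\tau$ takes infinitely many values on smooth complex
  curves of genus $6$.  More precisely there are complex numbers
  $a_n\to 3$ such that $\tau(C_{a_n})>\sqrt 6$ for all $n$ and
  $\tau(C_{a_n})\to\sqrt 6$.
\end{thm}

\begin{thm}\label{thm:rational}
  Suppose that $a\ne 3$ is a rational number with
  $a\equiv 3\pmod{11^{10}}$, or that $a$ is transcendental.  Then
  $$\tau(C_a)=\sqrt 6.$$
\end{thm}

Thus the locus in $M_6$ on which $\tau=\sqrt 6$ contains infinitely many
curves defined over $\QQ$, but it is not Zariski open.  By
semicontinuity \cite[2.1]{Ross}, Theorem \ref{thm:rational} also
contains the case $g=6$ of Conjecture \ref{conj:K}.  The curves in this
theorem have two further properties.

\begin{thm}\label{thm:further}\
  \begin{enumerate}
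  \item If $\tau(C_a)=\sqrt 6$ then $C_a^{(2)}$ and $C_a\times C_a$
    contain infinitely many irreducible curves of negative
    self-intersection.
  \item If $p\ge 5$ and $a\in\overline{\mathbb F}_p\setminus\{-1,0,2,3\}$
    then $\tau(C_a)>\sqrt 6$.
  \end{enumerate}
\end{thm}

The nef cone of $C\times C$ is never polyhedral \cite{Rab}, but I do not
know of an earlier example in characteristic zero with infinitely many
negative curves.  Examples of a different kind in which nefness is lost
under reduction are due to Langer \cite{Lan}.

All three theorems come from a reduction to a dynamical problem.  We
construct a finite morphism from $C_a^{(2)}$ to the blowup of a fixed
quartic del Pezzo surface along two curvilinear schemes, of lengths $2$
and $3$.  Applying Bertini and Geiser involutions in turn moves these
schemes, and $\tau(C_a)=\sqrt 6$ exactly when this process never stops
(Theorem \ref{thm:criterion}).  As $a\to 3$ the starting configuration
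tends to a fixed point of the process.  Theorem \ref{thm:rational} comes
from the $11$-adic dynamics near such a fixed point, and Theorem
\ref{thm:infinite} from the complex dynamics.

\begin{rmk}
  The idea of obtaining an irrational nef class from an infinite
  sequence of Cremona transformations, with nefness failing when the
  sequence breaks down, is taken from Lesieutre \cite{Les}, who applied
  it to ten points in the plane.  A similar iteration is used by
  Laface-Ugaglia \cite{LU1}, building on work of Dionne-Roth.  That such
  transformations act linearly on points of an anticanonical curve is
  classical (see \cite{McM}).  What is added here is that the threshold
  of a smooth curve can be governed by a process of this kind, together
  with the analysis of the particular orbits that arise.
\end{rmk}

\begin{rmk}
  The target of our morphism is the quotient $C_a^{(2)}/S_4$, although
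  the proofs do not use this.  The pencil was chosen because the sum of
  the curves fixed by the nine involutions in $S_4$ has the same
  intersection with $x$ and $\delta$ as the canonical class.  So the
  plane spanned by $x$ and $\delta$ is orthogonal to the canonical class
  of the quotient.  This is a strong restriction, and we do not settle
  the two questions above in any other genus.
\end{rmk}

\noindent {\bf Notation and conventions:} In Sections \ref{sec:prelim}
and \ref{sec:proofs} the ground field $k$ is algebraically closed of
characteristic different from $2$ and $3$.  Always
$a\notin\{-1,0,2,3\}$ and $b=a-2$.  Divisors on normal surfaces are
taken up to numerical equivalence unless we say otherwise, and pullbacks
under blowups are suppressed.  An \emph{$n$-jet} on a surface is a
subscheme of its smooth locus isomorphic to
$\operatorname{Spec}k[t]/(t^n)$.

\section{Preliminaries}\label{sec:prelim}

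\subsection{Geiser and Bertini involutions}\label{sec:dp}

We use the following standard facts \cite{Dem,HW}.  Let $V$ be a
projective surface with Du Val singularities such that $-K_V$ is nef and
$K_V^2=2$ (resp.\ $K_V^2=1$).  Then $H^i(-mK_V)=0$ for $i>0$ and
$m\ge 0$, and $|-2K_V|$ is free.  The anticanonical ring is that of a
hypersurface $\bar V$ of degree $4$ in $\PP(1,1,1,2)$ (resp.\ of degree
$6$ in $\PP(1,1,2,3)$), and the birational morphism $V\to\bar V$
contracts exactly the curves orthogonal to $K_V$.  The surface $\bar V$
is a double cover of $\PP^2$ (resp.\ $\PP(1,1,2)$), and the covering
involution $\iota$ is called the Geiser (resp.\ Bertini) involution.  It
preserves every smooth $D\in|-K_V|$, and on $D$ it is the involution
given by the degree two pencil $|-K_V|_D|$ (resp.\ $|-2K_V|_D|$).

By the vanishing just stated, in a flat projective family of such
surfaces the anticanonical ring commutes with base change.  Hence
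$\bar V$ and $\iota$ exist in families over $\ZZ[1/6]$.

\subsection{A quartic del Pezzo surface}

Let $S\subset\PP^4$ be the closure of
$$S^\circ=\{[1:z:z^2:w:w^{-1}] : z\in k,\ w\in k^*\}.$$
It is the intersection of the quadrics $y_0y_2=y_1^2$ and
$y_3y_4=y_0^2$, its singular points have types $A_3,A_1,A_1$, and $-K_S$
is the hyperplane class $H$.  The complement of $S^\circ$ consists of
two lines $\Lambda,\Lambda'$, and
$\operatorname{div}w=2\Lambda'-2\Lambda$.  Since $S^\circ$ has trivial
class group, every divisor on $S$ is $\QQ$-linearly equivalent to a
multiple of $H$.  Affine changes of $z$ and scalings of $w$ extend to
automorphisms of $S$.

For an $n$-jet $Z\subset S$ with $n\in\{2,3\}$ let $S_Z$ be the blowup
of its ideal, and let $E_Z$ be the reduced exceptional curve.  Locally
the ideal is $(x_1^n,x_2)$, and the order of vanishing along $E_Z$ is
the monomial valuation with weights $(1,n)$.  The surface $S_Z$ has one
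new singular point, of type $A_{n-1}$, and
$$E_Z^2=-1/n,\qquad -K_{S_Z}=H-nE_Z,\qquad K_{S_Z}^2=4-n.$$
We call $Z$ \emph{admissible} if $-K_{S_Z}$ is ample.  In that case
$S_Z$ carries a Geiser or Bertini involution $\iota_Z$.  The quotient
has Picard number one and $-K_{S_Z}.E_Z=1$, so
\begin{equation}\label{eq:iotaE}
  E_Z+\iota_Z(E_Z)=-\tfrac{2}{4-n}\,K_{S_Z}.
\end{equation}

\begin{lem}\label{lem:admissible}
  Let $Z$ be the $n$-jet of a graph $w=f(z)$ at a point of $S^\circ$.
  Suppose that $f'\neq 0$ at this point, and if $n=3$ suppose also that
  $f''$, $(1/f)''$ and $(f'/f)'$ are non-zero there.  Then $Z$ is
  admissible.
\end{lem}

\begin{proof}
  We may assume the point is $(z,w)=(0,1)$.  If $Z$ is not admissible
  then by the Nakai criterion there is an irreducible curve
  $\Gamma\subset S$, of degree $d$ say, whose proper transform satisfies
  $$0\ge -K_{S_Z}.\tilde\Gamma=d-\operatorname{ord}_{E_Z}(\Gamma).$$
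  Since $h^0(-K_{S_Z})\ge 2$, the curve $\Gamma$ is a component of a
  hyperplane section $\lambda w+\lambda'w^{-1}=q(z)$ with $\deg q\le2$.
  So it is a conic $z=0$ or $w=1$, or a twisted cubic on which $w$ or
  $w^{-1}$ is a linear function of $z$, or an irreducible hyperplane
  section.

  The order along $E_Z$ of a smooth branch is the length of its
  intersection with $Z$.  So for a conic we get $f'=0$, and for a cubic
  we get $n=3$ and $f''=0$ or $(1/f)''=0$.  If $d=4$ then $\Gamma$ must
  be singular at the point, so its equation is $w-2+w^{-1}=cz^2$ with
  $c\ne 0$.  This has two smooth transverse branches, so $n=3$ and one
  branch contains $Z$.  Expanding that branch to second order gives
  $(f'/f)'=0$.
\end{proof}

\subsection{Moves}

By a \emph{pair} $(A,B)$ we mean a $2$-jet $A$ and a $3$-jet $B$ on $S$
with distinct supports.  Let $Y(A,B)$ be the blowup of both.  The
\emph{Geiser move} is \emph{possible} if $A$ is admissible and
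$\iota_A(B)$ is disjoint from $E_A$, and it then replaces $(A,B)$ by the
pair $(A,\iota_A(B))$.  The \emph{Bertini move}
$(A,B)\mapsto(\iota_B(A),B)$ is defined by exchanging the roles of $A$
and $B$.  A possible move is undone by repeating it, and the involution
lifts to an isomorphism between the blowups of the old and new pairs.

Let $K$ be the canonical class of $Y=Y(A,B)$ and put $G_A=E_A-K$ and
$G_B=E_B-K$.  Since $K^2=K.E_A=K.E_B=-1$ these classes are orthogonal to
$K$, and
$$G_A^2=\tfrac12,\qquad G_A.G_B=1,\qquad G_B^2=\tfrac23.$$
It follows that the class
$$L=G_A-\tfrac12(3-\sqrt6)\,G_B$$
has square zero.

\begin{prop}\label{prop:moves}
  Starting from $(A,B)$ perform Bertini and Geiser moves alternately,
  beginning with a Bertini move.  Then $L$ is nef if and only if all of
  these moves are possible.  In that case $Y$ contains infinitely many
  irreducible curves of negative self-intersection.
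\end{prop}

\begin{proof}
  Put $(n_i,t_i)=(3,\frac12(3-\sqrt6))$ for odd $i$ and
  $(n_i,t_i)=(2,\frac23(3-\sqrt6))$ for even $i$.  Note that
  $0<t_i<1/2$.  Define classes by
  $$G_0=G_B,\qquad G_1=G_A,\qquad G_{i+1}=(n_i+1)G_i-G_{i-1},\qquad E_i=G_i+K.$$
  Since $t_i(n_i+1-t_{i+1})=1$, every $L_i=G_i-t_iG_{i-1}$ is a positive
  multiple of $L_1=L$.  As $L^2=0$ and $L.G_0>0$ this gives
  \begin{equation}\label{eq:decay}
    L.G_i=t_i\,L.G_{i-1}>0.
  \end{equation}

  Suppose the first $i-1$ moves are possible.  We claim that they
  exhibit $Y$ as the blowup of an $n_i$-jet $Z$ and a $(5-n_i)$-jet $Z'$
  whose exceptional curves have classes $E_{i-1}$ and $E_i$.  Granting
  this, $-K_{S_Z}$ has class $P=-K+(5-n_i)E_i$, and if $Z$ is admissible
  then \eqref{eq:iotaE} shows that the total transform of
  $\iota_Z(E_Z)$ has class $E_{i+1}$.  So the claim follows by
  induction.

  Suppose the $i$th move is the first that is impossible.  If $Z$ is not
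  admissible there is an irreducible curve $\Gamma\ne E_Z$ in $S_Z$ with
  $P.\Gamma\le 0$, and it meets $E_Z$ since $H.\Gamma>0$.  Then
  $$L_i=(1-t_i)P-t_iE_{i-1}-\bigl((5-n_i)(1-t_i)-1\bigr)E_i$$
  is negative on the proper transform of $\Gamma$.  If $Z$ is admissible
  then $\iota_Z(E_Z)$ passes through the support of $Z'$.  Hence
  $E_{i+1}-E_i=G_{i+1}-G_i$ is effective, and $L$ is negative on it by
  \eqref{eq:decay}.  In both cases $L$ is not nef.

  Now suppose all the moves are possible.  Then the $E_i$ are classes of
  irreducible negative curves, and they are distinct by
  \eqref{eq:decay}.  Let a bar denote conjugation of $\sqrt6$.  We have
  $\sqrt6\,G_0=L-\bar L$, so \eqref{eq:decay} and the conjugate
  equality give
  $$\sqrt6\,G_i=\bar t_1\cdots\bar t_i\,L-t_1\cdots t_i\,\bar L,$$
  where $\bar t_i>2$.  The pullback of $H$ under the $i$th blowdown is
  the nef class $n_iG_{i-1}+(5-n_i)G_i+4K$.  The rays spanned by these
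  classes converge to the ray of $L$, so $L$ is nef.
\end{proof}

\section{Proofs}\label{sec:proofs}

From now on $A$ denotes the $2$-jet of $w=1+z$ at $(0,1)$, which is
admissible by Lemma \ref{lem:admissible}.  In this section we prove the
following reduction and deduce Theorem \ref{thm:further}.

\begin{thm}\label{thm:criterion}
  For each $a$ there are a pair $(A,B_a)$, for which the Geiser move is
  impossible, and a finite surjective morphism
  $\phi\colon C_a^{(2)}\to Y(A,B_a)$ with
  $$\phi^*G_B=4x,\qquad \phi^*G_A=8x-\delta.$$
  Consequently $\tau(C_a)=\sqrt6$ if and only if all the moves in
  Proposition \ref{prop:moves} are possible for $(A,B_a)$.
\end{thm}

We begin with an equation for $S_A$.  Put $m=w-2+w^{-1}$ and
\begin{equation}\label{eq:luy}
  \ell=\frac{z^2}{m},\qquad u=\frac{2z-w+w^{-1}}{m},\qquad
  y=\frac{z\,(z(w-w^{-1})-2m)}{m^2}.
\end{equation}

\begin{lem}\label{lem:doubleplane}
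  The surface $S_A$ is the double plane
  $$y^2=\ell\,(u^2+\ell-1),$$
  branched along this cubic and the line at infinity, and $E_A$ is the
  closure of the curve $\ell=1$, $y=u$.  In the chart $(z,\theta)$ of
  $S_A$ given by $w=1+z+z^2\theta$ we have $\ell=1+uz+O(z^2)$.
\end{lem}

\begin{proof}
  The linear forms vanishing on $A$ are spanned by $m$, $z^2$ and
  $2z-w+w^{-1}$, so $(\ell,u)$ is the anticanonical double cover.  The
  equation follows from $(w-w^{-1})^2=m(m+4)$.  The branch quartic is
  reduced, so the double plane is normal and hence equal to $S_A$.
  Expanding in the given chart we find $u=1-2\theta+O(z)$, then
  $\ell=1+uz+O(z^2)$ and $y=u+O(z)$.
\end{proof}

Next we describe $C_a$.  Let $\omega$ be a primitive cube root of unity
and put
$$F(t)=t^3+at^2+at+1,\qquad F_j(t)=F(\omega^jt)\quad(j=0,1,2).$$
The cubic $F$ has a repeated root only for $a=-1,3$, and two of the
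$F_j$ have a common root only for $a=0,2$.  Hence
$[v_0^2:v_1^2:v_2^2]=[F_0:F_1:F_2]$ defines a connected
$(\ZZ/2)^2$-cover of $\PP^1$ with nine branch points, which has genus
$6$.  Substituting $F_j$ for $v_j^2$ turns both sides of
\eqref{eq:pencil} into $27a^3t^3(t^3+1)$, and
$t=\sum\omega^jv_j^2/\sum\omega^{2j}v_j^2$.  So this cover is $C_a$.

On $C_a\times C_a$ put $s=t_1+t_2$, $r=t_1t_2$, $q=1+r^3$ and
$X_j=\sqrt{F_j(t_1)}\sqrt{F_j(t_2)}$.  The $X_j$ are defined up to a
common sign, and the products $X_iX_j$ are rational functions on
$C_a^{(2)}$.  Write $X_j=U+\omega^jV+\omega^{2j}W$.  Expanding
$X_j^2=F_j(t_1)F_j(t_2)$ gives
\begin{align*}
  W^2+2UV&=a(rs^2+s+br^2),\\
  V^2+2UW&=a(r^2s+s^2+br),\\
  U^2+2VW&=q+s^3+(a^2-3)rs.
\end{align*}
Define $f$ and $h$ by $V=h+rf$ and $W=f+r^2h$.  Subtract $r$ times the
second equation from the first, and $r^2$ times the first from the
second, and divide both by $1-r^3$.  The system becomes
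\begin{equation}\label{eq:system}
  \begin{aligned}
    f^2-rh^2+2Uh&=as,\\
    qh^2+2rfh+2Uf&=a(s^2+br),\\
    U^2+2qfh+2rf^2+2r^2h^2&=q+s^3+(a^2-3)rs.
  \end{aligned}
\end{equation}
On the diagonal $(U,V,W)=(t^3+1,at,at^2)$ and $h=at/(1+t^3)$, so in
particular $h\ne0$.  Now
$$\sigma=sh^2,\qquad \rho=rh^4,\qquad \chi=qh^6,\qquad \gamma=fh,\qquad \nu=Uh^3$$
are rational functions on $C_a^{(2)}$.  By \eqref{eq:system} they define
a rational map $\phi$ to the affine variety $\Sigma\subset\mathbb A^5$
with equations
\begin{equation}\label{eq:sigma}
  \begin{aligned}
    2\nu&=a\sigma-\gamma^2+\rho,\\
    \chi&=a(\sigma^2+b\rho)-2\rho\gamma-2\nu\gamma,\\
    (1-2\gamma)\chi&=\nu^2+2\rho\gamma^2+2\rho^2-\sigma^3-(a^2-3)\rho\sigma.
  \end{aligned}
\end{equation}

Let $Q\subset S_A$ be the reduced preimage of the line at infinity, so
that $2Q\in|-K_{S_A}|$.  Choose $\kappa$ with $\kappa^2=a^2b(a+1)$.

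\begin{lem}\label{lem:sigma}
  There is an isomorphism $\Sigma\simeq S_A\setminus Q$ under which
  \begin{equation}\label{eq:change}
    \ell=1+\sigma-2\gamma,\qquad \kappa u=ab+3(a-1)\gamma-3\sigma,
  \end{equation}
  and $E_A$ is given by $\sigma=2\gamma$, $\rho=\gamma^2$.  The
  functions $\sigma,\rho,\chi$ extend to sections of
  $-K_{S_A},-2K_{S_A},-3K_{S_A}$ which agree on $Q$ with
  $\sigma,\gamma^2,-2\gamma^3$.
\end{lem}

\begin{proof}
  Eliminating $\nu$ and $\chi$ from \eqref{eq:sigma} leaves
  $\frac94\rho^2+p_1\rho+p_0=0$, where
  \begin{align*}
    p_1&=-\tfrac92\gamma^2+(2ab+3)\gamma-b(a+\tfrac32)\sigma-ab,\\
    p_0&=\tfrac14(a\sigma-\gamma^2)^2+(2\gamma-1)(a\sigma^2-a\sigma\gamma+\gamma^3)-\sigma^3.
  \end{align*}
  On expanding, the discriminant is found to factor as
  $$p_1^2-9p_0=(1+\sigma-2\gamma)
  \Bigl(\bigl(ab+3(a-1)\gamma-3\sigma\bigr)^2+\kappa^2(\sigma-2\gamma)\Bigr).$$
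  Since $a\ne3$, \eqref{eq:change} is an affine change of coordinates.
  Putting $\kappa y=-\frac92\rho-p_1$ we obtain the equation of Lemma
  \ref{lem:doubleplane}.  When $\sigma=2\gamma$ we have
  $\kappa(y-u)=\frac92(\gamma^2-\rho)$, which gives the description of
  $E_A$.  Along $Q$ the functions $\sigma$ and $\gamma$ have double
  poles and $y$ has a triple pole.  So $\rho-\gamma^2$ has a pole of
  order at most $3$.  As
  $\chi=(ab-3\gamma)\rho+a\sigma^2-a\sigma\gamma+\gamma^3$, the function
  $\chi+2\gamma^3$ has a pole of order at most $5$.
\end{proof}

The origin of $\Sigma$ is the point $\ell=1$, $y=u=ab/\kappa\ne0$ of
$E_A$, and $\sigma,\gamma$ are local coordinates there.  Let
$B_a'\subset S_A$ be the $3$-jet at the origin with ideal
$(\gamma^3,a\sigma-\gamma^2)$, and let $Y$ be the blowup of $S_A$ along
$B_a'$, with exceptional curve $E_B$.  The Geiser involution changes the
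sign of $y$, so $B_a=\iota_A(B_a')$ is disjoint from $E_A$.  Thus
$(A,B_a)$ is a pair for which the Geiser move is impossible.  We
identify $Y$ with $Y(A,B_a)$ by means of $\iota_A$.

Let $R\subset Y$ be the proper transform of the curve $\sigma=2\gamma$,
$\rho=\gamma^2$.  This curve is transverse to $B_a'$, so using
\eqref{eq:iotaE} we have
\begin{equation}\label{eq:classes}
  G_B=2Q-2E_B,\qquad R=2G_B-G_A.
\end{equation}

\begin{lem}\label{lem:psi}
  The map $\psi=[\sigma:\rho:\chi]$ is a finite morphism
  $Y\to\PP(1,2,3)$, and $\psi^*\OO(6)$ has class $6G_B$.
\end{lem}

\begin{proof}
  Along $E_B$ the functions $\gamma$, $\sigma$ and $a\sigma-\gamma^2$
  vanish to orders $1$, $2$ and $3$.  So $p_0$ vanishes to order at
  least $4$.  The same holds for $\rho$, because $\frac94\rho+p_1$ is a
  unit at the origin.  By \eqref{eq:sigma} the initial form of $2\nu$ is
  that of $a\sigma-\gamma^2$, so $\gamma$ and $\nu$ are weighted
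  homogeneous coordinates on $E_B=\PP(1,3)$.  Moreover $\chi$ vanishes
  to order $6$, with initial form congruent to $\nu^2$ modulo $\gamma$.
  Hence $\sigma^6,\rho^3,\chi^2$ are sections of $\OO_Y(12Q-12E_B)$ with
  no common zero on $E_B$.  They have none on $Q$ by Lemma
  \ref{lem:sigma}, and by \eqref{eq:sigma} their only common zero in
  $\Sigma$ is the origin.  So $\psi$ is a morphism and
  $\psi^*\OO(6)=6G_B$.

  Suppose $\psi$ contracts a curve.  This curve is not $E_B$ or $Q$,
  since $G_B$ is positive on both, and it meets $Q$ since $Q$ is ample
  on $S_A$.  So its image lies on $\chi^2=4\rho^3$, and can be written
  $[s:r:q]$ with $(s,r,q)=(1,0,0)$ or $(s,1,2)$.  For this triple the
  system \eqref{eq:system} has infinitely many solutions $(U,f,h)$.
  This is not the case for $(1,0,0)$, where $U^2=1$ and $U$ determines
  $f$ and $h$.  For $(s,1,2)$ put $V=f+h$.  The system reads
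  \begin{gather*}
    V^2+2h(U-V)=as,\qquad 2UV-2h(U-V)=a(s^2+b),\\
    U^2+2V^2=2+s^3+(a^2-3)s.
  \end{gather*}
  These equations determine $(U-V)^2$ and $(U+2V)^2$, so there are only
  finitely many possibilities for $(U,V)$.  One of them must leave $h$
  undetermined, so that $U=V$ and $V^2=as$.  The second equation then
  gives $a=2+2s-s^2$, and the third becomes
  $$(s-1)^3(s-2)(s+1)=0.$$
  Thus $a\in\{3,2,-1\}$, which we have excluded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
  The composite $\psi\circ\phi$ is $[s:r:1+r^3]$.  This is the finite
  morphism $C_a^{(2)}\to(\PP^1)^{(2)}=\PP^2$ followed by the finite
  morphism $[z_0:z_1:z_2]\mapsto[z_1:z_0z_2:z_0^3+z_2^3]$.  So $\phi$ is
  dominant, and by Lemma \ref{lem:psi} both $C_a^{(2)}$ and $Y$ are the
  normalisations of $\PP(1,2,3)$ in their function fields.  Hence $\phi$
  is a finite morphism.  As $t$ has degree $4$, a line in $\PP^2$ pulls
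  back to $4x$, and thus $\phi^*G_B=4x$.

  We claim that $\phi^*R=\Delta$.  Since $\sigma^2=4\rho$ on $R$, every
  component of $\phi^{-1}(R)$ lies over the conic $t_1=t_2$.  So it is
  either $\Delta$ or one of the three curves $\{p+j(p)\}$, where $j$ is
  a covering involution of $t$.  Such a component maps onto $R$, so
  $2f=sh$ on it.  But when $t_1=t_2=t$,
  $$(1-r^3)(2f-sh)=2(1+t^3)(W-tV)=\tfrac23(1+t^3)\sum_i(\omega^i-t\omega^{2i})X_i.$$
  The sum vanishes on $\Delta$, where $X_i=F_i(t)$.  On each of the
  other three curves one of its terms changes sign, so it does not
  vanish.  Finally $\sigma^2-4\rho=(t_1-t_2)^2h^4$ has a simple zero
  along $\Delta\subset C_a^{(2)}$, which proves the claim.

  By \eqref{eq:classes} we get $\phi^*G_A=8x-\delta$, and therefore
  $$\phi^*L=2\bigl((\sqrt6+1)x-(\delta/2)\bigr).$$
  This class is nef if and only if $L$ is nef, so the last statement
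  follows from Proposition \ref{prop:moves}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:further}]
  If $\tau(C_a)=\sqrt6$ then $Y$ contains infinitely many negative
  curves by Proposition \ref{prop:moves}.  The pullback of each under a
  finite morphism has negative square, and so has a negative component.
  This proves (1).

  For (2) suppose all the moves are possible, and let
  $\Pi_0=(A,B_a),\Pi_1,\Pi_2,\ldots$ be the resulting pairs.  The
  involutions are canonical, so all the $\Pi_i$ are defined over one
  finite field.  Hence $\Pi_{2i}=\Pi_{2j}$ for some $i<j$, and undoing
  moves gives $\Pi_0=\Pi_{2(j-i)}$.  The latter pair was produced by a
  Geiser move, so the Geiser move is possible for it.  This contradicts
  Theorem \ref{thm:criterion}.
\end{proof}

\section{Application to parameters near $a=3$}

We now prove Theorems \ref{thm:rational} and \ref{thm:infinite}.  The
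first step is to extend the moves to configurations in which both jets
have moved to one point of the line $\Lambda$.

\subsection{The moves near a fixed point}

The functions $\xi=1/z$ and $\eta=w/z^2$, with $\eta\ne0$, are
coordinates on a smooth open subset of $S$ in which $\Lambda$ is given
by $\xi=0$.  Let $T\subset\mathbb A^7_{\ZZ[1/6]}$ be the open set of
triples $\bt=(\alpha,\beta,c)$, where $c=c_0+c_1\xi+\cdots+c_4\xi^4$ and
$c(\alpha)c(\beta)\ne0$.  Let $A_\bt$ be the $2$-jet of the curve
$\eta=c(\xi)$ at $\xi=\alpha$, and let $B_\bt$ be its $3$-jet at
$\xi=\beta$.  Using the proper transform of this curve we regard $B_\bt$
as a jet on $S_{A_\bt}$, and $A_\bt$ as a jet on $S_{B_\bt}$, even when
$\alpha=\beta$.  Put $T_0=\{\alpha=\beta=0\}$.

\begin{lem}\label{lem:local}
  There are morphisms $\Psi_A,\Psi_B$ from an open neighbourhood of
  $T_0$ to $T$ with the following properties.
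  \begin{enumerate}
  \item If $A_\bt$ is admissible and $\bt'=\Psi_A(\bt)$, then
    $A_{\bt'}=A_\bt$ and $B_{\bt'}$ is the image of $B_\bt$ under the
    Geiser involution of $S_{A_\bt}$.  The same holds for $\Psi_B$ with
    the roles of the jets exchanged.
  \item $\Psi_A$ and $\Psi_B$ restrict to the same involution of $T_0$,
    which fixes the points with $c_1=c_3=0$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Let $Z$ be the jet that is blown up, of length $n$, and let $Z'$ be
  the other.  Consider first a geometric point of $T_0$.  After
  translating $z$ we may assume $c_1=0$.  Then $Z$ lies on the
  hyperplane sections $w-\lambda w^{-1}=c_0z^2+c_2$, which are smooth
  for general $\lambda$, so $-K_{S_Z}$ is nef.  It is orthogonal to the
  proper transform $\tilde\Lambda$, and to no other irreducible curve
  since $S_Z$ has Picard number two.

  The automorphism $j(\xi,\eta)=(-\xi,\eta)$ of $S$ preserves $Z$.  The
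  linear forms on $S$ are spanned by $1,\xi,\xi^2,\eta,\xi^4/\eta$, and
  those vanishing on $Z$ have no term in $\xi$.  So $j$ preserves every
  member of $|-K_{S_Z}|$.  For $n=2$ it therefore induces the Geiser
  involution.  For $n=3$ it acts on a general member as a non-trivial
  involution fixing the base point, and so induces the Bertini
  involution.  In the original coordinates $j$ is
  $(z,w)\mapsto(-z-c_1/c_0,w)$ in both cases.

  Now work over the local ring $\OO$ of $T$ at a point of $T_0$, and to
  fix notation take $Z=A_\bt$.  The blowups $S_Z$ form a flat family, so
  by Section \ref{sec:dp} we have a morphism $S_Z\to\bar S_Z$ and an
  involution $\iota$ of $\bar S_Z$ over $\OO$.  The morphism is an
  isomorphism near every point of the closed fibre outside
  $\tilde\Lambda$.  Consider the chart $(\xi,\theta)$ of $S_Z$ given by
  $\eta=c(\xi)+(\xi-\alpha)^2\theta$, which does not meet
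  $\tilde\Lambda$.  It contains $Z'$, and on the closed fibre it also
  contains $\iota(Z')=j(Z')$, on which $\xi$ is a coordinate.  Hence
  over $\OO$ the scheme $\iota(Z')$ is given by
  $$(\xi-\beta')^3=0,\qquad\theta=\theta_0(\xi)$$
  for some $\beta'\in\OO$ and some $\theta_0\in\OO[\xi]$ of degree at
  most two.  We put
  $$\Psi_A(\bt)=\bigl(\alpha,\ \beta',\ c+(\xi-\alpha)^2\theta_0\bigr).$$
  The construction spreads out to a neighbourhood of the chosen point,
  and satisfies (1) by base change.  Property (1) determines $\Psi_A$ at
  the generic point of $T$, so these local morphisms glue.  The
  construction of $\Psi_B$ is the same.  On $T_0$ both maps apply $j$ to
  the $5$-jet of $\eta=c(\xi)$ at $\xi=0$, which gives (2).
\end{proof}

Put $\Psi=\Psi_B\circ\Psi_A$ and $\bt_\lambda=(0,0,1+\lambda\xi^4)$.  To
find the derivative of $\Psi$ at this fixed point, take a complex number
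$\lambda\neq0$ and consider the smooth hyperplane section
$$D:\quad w-\lambda w^{-1}=z^2.$$
This is an elliptic curve, and we take as origin the point $O$ where it
meets $\Lambda$.  From the divisor of $w$ we see that $H|_D\sim4O$.  For
$(p,q)\in D^2$ we consider the $2$-jet of $D$ at $p$ and its $3$-jet at
$q$.

\begin{lem}\label{lem:linear}\
  \begin{enumerate}
  \item The jets of $D$ at a non-torsion point are admissible.  The
    Geiser and Bertini moves act by
    $$(p,q)\mapsto(p,-2p-q)\qquad\text{and}\qquad(p,q)\mapsto(-p-6q,q).$$
  \item For every $\lambda$, including $\lambda=0$, the derivatives of
    $\Psi_A$ and $\Psi_B$ at $\bt_\lambda$ preserve the
    $(\alpha,\beta)$-plane and act on it by the same formulas.  The
    derivative of $\Psi$ is $M\oplus\operatorname{id}$, where
    $$M=\begin{pmatrix}11&6\\-2&-1\end{pmatrix}.$$
  \end{enumerate}
\end{lem}

\begin{proof}
  If $Z$ is a jet of $D$ at $p$ then $-K_{S_Z}$ is the class of the
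  proper transform $\tilde D$, so it is nef.  A curve orthogonal to it
  is disjoint from $\tilde D$, so its image in $S$ meets $D$ only at
  $p$.  This image is $\QQ$-linearly equivalent to a positive multiple
  of $H$, so $p$ is torsion.  By Section \ref{sec:dp} the two
  involutions act on $D$ through the pencils $|4O-2p|$ and $|8O-6q|$,
  which proves (1).

  Near $O$ the curve $D$ is a graph $\eta=1+\lambda\xi^4+O(\xi^8)$.  For
  $p,q$ near $O$ put $\pi(p,q)=(\xi(p),\xi(q),c)$, where $c$ is the
  remainder of this series modulo $(\xi-\xi(p))^2(\xi-\xi(q))^3$.  Then
  $\pi$ is a holomorphic embedding through $\bt_\lambda$, tangent to the
  $(\alpha,\beta)$-plane.  By (1) and continuity it intertwines $\Psi_A$
  and $\Psi_B$ with the two linear maps.  Together with Lemma
  \ref{lem:local}(2) this proves (2) for $\lambda\ne0$, and the case
  $\lambda=0$ follows by continuity.
\end{proof}

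\subsection{The position of the pencil}

\begin{lem}\label{lem:position}
  There are series $e_0,\ldots,e_4\in\ZZ[1/6][[\epsilon]]$, convergent
  for small complex $\epsilon$ and with $e_4(0)=-1/48$, for which the
  following holds.  Let $a=3+\epsilon$, where $\epsilon\neq0$ is either
  a small complex number or lies in $11\ZZ_{11}$.  Then for every
  $\alpha\ne0$ an automorphism of $S$ carries $(A,B_a')$ to
  $(A_\bt,B_\bt)$, where
  \begin{equation}\label{eq:start}
    \bt=\Bigl(\alpha,\ \alpha,\ 1+\epsilon\sum_{i=0}^4e_i(\epsilon)\,\alpha^{-i}\xi^i\Bigr).
  \end{equation}
\end{lem}

\begin{proof}
  Take the branch
  $\kappa=6+\frac{23}{4}\epsilon+\cdots\in\ZZ[1/2][[\epsilon]]$.
  Substituting $\sigma=\gamma^2/a$ in \eqref{eq:change} shows that
  $B_a'$ is the $3$-jet of the arc $u=u_0+u_1(\ell-1)+u_2(\ell-1)^2$,
  where
  $$u_0=\frac{ab}{\kappa},\qquad u_1=-\frac{3(a-1)}{2\kappa},\qquad u_2=\frac{3(a-3)}{8a\kappa}.$$
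  This arc is transverse to $E_A$.  So its image in $S$ is a graph
  $w=w(z)$, and $(A,B_a')$ is determined by $w(z)$ modulo $z^5$.
  Multiply the equation of the arc by $m$.  By \eqref{eq:luy} and Lemma
  \ref{lem:doubleplane} we have $m(\ell-1)=z^2-m$ and
  $m(\ell-1)^2\equiv u_0^2z^4$ modulo $z^5$.  With $v=u_0-u_1$ this
  gives
  \begin{equation}\label{eq:arc}
    (1+v)w-(1-v)w^{-1}\equiv 2v+2z-u_1z^2-u_2u_0^2z^4\pmod{z^5}.
  \end{equation}
  The derivative of the left side at $w=1$ is $2$, so the Taylor
  coefficients of $w$ up to $z^4$ are polynomials in the $u_i$ over
  $\ZZ[1/2]$.

  Put $\zeta=1+z/2$.  At $\epsilon=0$ we have
  $(u_0,u_1,u_2)=(\frac12,-\frac12,0)$ and so $w\equiv\zeta^2$.  As
  $\zeta^2,\zeta,\ldots,\zeta^{-2}$ is a basis of $\ZZ[1/2][z]/(z^5)$ we
  can write
  $$w\equiv\zeta^2+\epsilon\sum_{i=0}^4e_i(\epsilon)\,\zeta^{2-i}\pmod{z^5}.$$
  To first order $v=1-\epsilon/24$ and $u_2u_0^2=\epsilon/192$, and we
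  have $z^4\equiv16(\zeta-1)^4\zeta^{-2}$.  Comparing the coefficients
  of $\epsilon\zeta^{-2}$ in \eqref{eq:arc} gives
  $2e_4(0)-\frac1{24}=-\frac1{12}$, as required.  Finally apply the
  automorphism $(z,w)\mapsto(\zeta/\alpha,w/\alpha^2)$, after which
  $\xi=\alpha/\zeta$ and $\eta=w/\zeta^2$.
\end{proof}

Thus if $\bt$ is given by \eqref{eq:start}, the pair $(A,B_a)$ and its
successive images under the moves of Theorem \ref{thm:criterion} are
represented by
\begin{equation}\label{eq:orbit}
  \Psi_A(\bt),\quad\Psi(\bt),\quad\Psi_A\Psi(\bt),\quad\Psi^2(\bt),\quad\ldots
\end{equation}
for as long as the moves are possible and these points stay in the
neighbourhood of Lemma \ref{lem:local}.

\subsection{Curves over $\QQ$}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
  In both cases $\QQ(a)$ embeds in $\QQ_{11}$ in such a way that
  $\epsilon=a-3$ lies in $11^{10}\ZZ_{11}$.  Nefness is unchanged by
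  extension of algebraically closed fields, so we may work over
  $\overline\QQ_{11}$.

  Consider the points $\bt_0+121\,\mathbf y$ with
  $\mathbf y\in\ZZ_{11}^7$, where $\bt_0=(0,0,1)$.  By Lemma
  \ref{lem:local} the maps $\Psi_A$ and $\Psi_B$ fix $\bt_0$, and their
  Taylor series there have coefficients in $\ZZ_{11}$.  So they preserve
  this set of points.  In the coordinates $\mathbf y$ they are given by
  elements of the ring $\ZZ_{11}\langle\mathbf y\rangle$ of power series
  with coefficients tending to zero, and they are congruent to their
  linear parts modulo $121$.  Taking $\alpha=121$ in \eqref{eq:start}
  gives a point $\mathbf y^0$ of this set with $(y_1,y_2)=(1,1)$.

  If $y_1y_2\ne0$ then both jets are admissible.  Indeed, after scaling
  $z$ and $w$, each is a jet at $z=1$ of a graph $w=f(z)$ with
  $f\equiv z^2$ modulo $11$, so the four quantities in Lemma
  \ref{lem:admissible} are congruent to $2,2,6,-2$.  It is therefore
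  enough to show that $y_1$, $y_2$ and $y_1-y_2$ are non-zero at every
  point of \eqref{eq:orbit}.

  Under the linear maps of Lemma \ref{lem:linear} the orbit of $(1,1)$
  continues
  $$(1,-3),\ (17,-3),\ (17,-31),\ (169,-31),\ (169,-307),\ (1673,-307).$$
  Modulo $11$ these vectors are
  $$(1,8),\ (6,8),\ (6,2),\ (4,2),\ (4,1),\ (1,1),$$
  and then the sequence repeats.  So it remains only to show that
  $N=y_1-y_2$ is non-zero at $\Phi^k(\mathbf y^0)$ for all $k\ge1$,
  where $\Phi=\Psi^3$.

  For this we use the interpolation formula of Poonen \cite{Poo}.  The
  characteristic polynomial of $M$ is congruent to $X^2+X+1$ modulo
  $11$, so $\Phi$ is the identity modulo $11$.  Hence the operator
  $\nabla F=F\circ\Phi-F$ maps $\ZZ_{11}\langle\mathbf y\rangle$ into
  $11\,\ZZ_{11}\langle\mathbf y\rangle$.  Since $N(\mathbf y^0)=0$,
  $$N(\Phi^k(\mathbf y^0))=\sum_{j=1}^k\binom kj\,\nabla^jN(\mathbf y^0).$$
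  Now $\nabla N(\mathbf y^0)\equiv1673+307=11\cdot180$ modulo $121$, so
  the first term has valuation exactly $\operatorname{ord}_{11}(k)+1$.
  For $j\ge2$ the $j$th term has valuation at least
  $\operatorname{ord}_{11}(k)-\operatorname{ord}_{11}(j)+j$, which is
  larger.  So the sum is non-zero, all the moves are possible, and
  Theorem \ref{thm:criterion} gives $\tau(C_a)=\sqrt6$.
\end{proof}

\subsection{Accumulation of thresholds}

We now work over $\mathbb C$ and take $\lambda=-1/48$.  Putting
$\epsilon=\alpha^4$ in \eqref{eq:start} defines a holomorphic arc
$\bt(\alpha)$ in $T$ with $\bt(0)=\bt_\lambda$.  It is essential here
that $\lambda\ne0$, so that the curve $D$ of Lemma \ref{lem:linear} is
smooth.

The eigenvalues of $M$ are $\mu=5+2\sqrt6$ and $\mu^{-1}$, and its
eigenvectors have irrational slope.  Let $(d_1,d_2)\in\mathbb R^2$ be
the component of $(1,1)$ in the $\mu$-eigenspace, which is non-zero.
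Write $D=\mathbb C/\Omega$, with the uniformising parameter equal to
$\xi$ to first order.  For small $s\in\mathbb C$ put
$$\Gamma(s)=\pi(sd_1,sd_2),$$
where $\pi$ is the embedding in the proof of Lemma \ref{lem:linear}.
Then $\Psi(\Gamma(s))=\Gamma(\mu s)$.  The next lemma is a case of the
classical inclination lemma.

\begin{lem}\label{lem:limit}
  On some disc $|s|\le s_0$ the maps $\Psi^n(\bt(\mu^{-n}s))$ converge
  uniformly to $\Gamma(s)$.
\end{lem}

\begin{proof}
  Move $\bt_\lambda$ to the origin, and choose a norm for which
  $J=M\oplus\operatorname{id}$ has operator norm $\mu$.  On a small ball
  of radius $r$ the map $\Psi$ has Lipschitz constant $\mu(1+O(r))$.  It
  follows that there is an $r_0>0$ such that, for every $k$, the iterate
  $\Psi^k$ is defined on the ball of radius $r_0\mu^{-k}$ and has
  Lipschitz constant at most $2\mu^k$ there.

  Fix $l\ge0$.  If $s_0$ is small enough, independently of $l$ and
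  $n\ge l$, then the points $\Psi^l(\bt(\mu^{-n}s))$ and
  $\Gamma(\mu^{l-n}s)$ lie in the ball of radius $r_0\mu^{l-n}$.  Their
  difference is
  $$\mu^{-n}s\,J^l\bigl(\bt'(0)-\Gamma'(0)\bigr)+O_l(\mu^{-2n}).$$
  The vector $\bt'(0)-\Gamma'(0)$ has no component in the
  $\mu$-eigenspace, so its images under the $J^l$ have norm bounded by
  a constant $c$.  Applying $\Psi^{n-l}$ we get
  $$\limsup_{n\to\infty}\ \sup_{|s|\le s_0}\bigl|\Psi^n(\bt(\mu^{-n}s))-\Gamma(s)\bigr|\le 2cs_0\mu^{-l},$$
  and $l$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
  Choose $s^*\ne0$ with $s^*(d_1-d_2)\in\Omega$, so that $s^*d_1$ and
  $s^*d_2$ define the same point $p\in D$.  This point is not torsion,
  because $d_1/(d_1-d_2)$ is real and irrational.  Choose $l\ge1$ such
  that $s'=\mu^{-l}s^*$ satisfies $|s'|<s_0$.

  Starting from the pair $\Gamma(s')$ apply the two maps of Lemma
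  \ref{lem:linear}(1) alternately, beginning with the Geiser move.
  After $2l$ steps we reach $(p,p)$.  Read backwards, the earlier terms
  are
  $$(-7p,p),\quad(-7p,13p),\quad(-71p,13p),\quad\ldots$$
  By induction the two coefficients have opposite signs, the one just
  changed being the larger in absolute value.  So all these jets are
  admissible, the first $2l-1$ moves are possible, and the last move
  fails because the Bertini involution takes the $2$-jet to a point of
  the exceptional curve.

  Ampleness is an open condition and the involutions vary in families.
  So for all $\bt\in T$ near $\Gamma(s')$ the first $2l-1$ moves are
  possible and the last involution is defined.  Evaluating a local
  equation of the exceptional curve at the support of the image of the
  $2$-jet gives a holomorphic function $\Theta(\bt)$, which vanishes
  exactly when the last move fails.  The function $\Theta(\Gamma(s))$
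  vanishes exactly when $\mu^ls(d_1-d_2)\in\Omega$, so it has an
  isolated zero at $s'$.  By Lemma \ref{lem:limit} and Hurwitz's
  theorem, for large $n$ there are $s_n\to s'$ with
  $$\Theta\bigl(\Psi^n(\bt(\mu^{-n}s_n))\bigr)=0.$$

  Put $a_n=3+(\mu^{-n}s_n)^4$, so that $a_n\ne3$ and $a_n\to3$.  By
  \eqref{eq:orbit} the moves starting from $(A,B_{a_n})$ cannot all be
  possible.  Hence $\tau(C_{a_n})>\sqrt6$ by Theorem
  \ref{thm:criterion}.

  Finally let $\tau_0>\sqrt6$ be rational.  The set of $a$ for which
  $(\tau_0+1)x-(\delta/2)$ is ample on $C_a^{(2)}$ is Zariski open.  It
  is non-empty by Theorem \ref{thm:rational}, so it contains $a_n$ for
  all large $n$.  Thus $\tau(C_{a_n})\to\sqrt6$, and these thresholds
  take infinitely many values.
\end{proof}

\begin{thebibliography}{10}

\bibitem{Bas}
F.~Bastianelli.
\newblock On symmetric products of curves.
\newblock {\em Trans. Amer. Math. Soc.}, 364(5):2493--2519, 2012.

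\bibitem{CK}
C.~Ciliberto and A.~Kouvidakis.
\newblock On the symmetric product of a curve with general moduli.
\newblock {\em Geom. Dedicata}, 78(3):327--343, 1999.

\bibitem{Dem}
M.~Demazure.
\newblock Surfaces de Del Pezzo II--V.
\newblock In {\em S\'eminaire sur les singularit\'es des surfaces}, volume 777 of {\em Lecture Notes in Math.} Springer, 1980.

\bibitem{HW}
F.~Hidaka and K.~Watanabe.
\newblock Normal Gorenstein surfaces with ample anti-canonical divisor.
\newblock {\em Tokyo J. Math.}, 4(2):319--330, 1981.

\bibitem{K}
A.~Kouvidakis.
\newblock Divisors on symmetric products of curves.
\newblock {\em Trans. Amer. Math. Soc.}, 337(1):117--128, 1993.

\bibitem{LU1}
A.~Laface and L.~Ugaglia.
\newblock Irrational Seshadri constants from dihedral orbits.
\newblock arXiv:2609.26521, 2026.

\bibitem{LU2}
A.~Laface and L.~Ugaglia.
\newblock Maximal multipoint Seshadri constants and non-polyhedral nef cones.
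\newblock arXiv:2612.07738, 2026.

\bibitem{Lan}
A.~Langer.
\newblock Generic positivity and foliations in positive characteristic.
\newblock {\em Adv. Math.}, 277:1--23, 2015.

\bibitem{Les}
J.~Lesieutre.
\newblock The diminished base locus is not always closed.
\newblock {\em Compos. Math.}, 150(10):1729--1741, 2014.

\bibitem{McM}
C.~T. McMullen.
\newblock Dynamics on blowups of the projective plane.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 105:49--89, 2007.

\bibitem{OAI}
OpenAI.
\newblock Nagata's conjecture for plane curves.
\newblock Preprint, github.com/openai/math, 2026.

\bibitem{Poo}
B.~Poonen.
\newblock $p$-adic interpolation of iterates.
\newblock {\em Bull. Lond. Math. Soc.}, 46(3):525--527, 2014.

\bibitem{Rab}
A.~Rabindranath.
\newblock Some surfaces with non-polyhedral nef cones.
\newblock arXiv:1502.06061, 2015.

\bibitem{Ross}
J.~Ross.
\newblock Seshadri constants on symmetric products of curves.
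\newblock {\em Math. Res. Lett.}, 14(1):63--75, 2007. arXiv:math/0608224.

\end{thebibliography}

\end{document}
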